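# Exact Gravitational Response of Laughlin States on a Cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Curvature attracts a quantum Hall fluid. At the tip of a cone, the amount of fluid that gathers is expected to measure the mean orbital spin, and its moment of inertia the chiral central charge. Both have been measured in photonic Landau levels, where the particles do not interact and the relations can be checked orbital by orbital. For interacting fluids the relations have rested on an assumption of screening. In this work we prove them for the bosonic $\nu=1/2$ and fermionic $\nu=1/3$ Laughlin states, for every cone angle and every tip flux that leaves the state normalizable. The central charge is exactly one. The moments converge exponentially in the radius of the observation window, uniformly in particle number. A local distortion of the tip, of any strength, adds one explicit term to the second moment. The only many-body input is the recently established spectral gap of the flat-space parent Hamiltonians.

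---

The Hall conductance is only one of the invariants of a quantum Hall phase. The mean orbital spin $\bar s$ [2] and the chiral central charge $c$ describe its response to geometry, and are much harder to reach by transport. Schine, Chalupnik, Can, Gromov and Simon [1] extracted both from the density near a cone tip in a twisted optical resonator. They derived the necessary sum rules for filled Landau levels and proposed the same measurement for interacting photons. Two-photon Laughlin states have since been made [3].

The Laughlin sum rules were predicted by Can, Chiu, Laskin and Wiegmann [4], who closed a Ward identity with an assumed form for the two-point function. Numerical work supports the prediction [5,6]. The case of a flux in the flat plane has been derived assuming screening [7,8]. Screening is the main difficulty. The Laughlin density is that of a Coulomb gas at inverse temperature $2/\nu$, and the recent proof of a fluid phase [9] covers inverse temperatures up to $2$, which excludes all fractional fillings. We know of no earlier proof of the cone sum rules for an interacting state.

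Here we give one, starting from the Laughlin gap in flat space [10–13]. We first state the result, then describe the screening properties behind it, and show how they produce the central charge. Complete proofs are in the appendices.

## Cone Probes of an Interacting Fluid

Set $l_B=1$. Points on the cone are $\xi=re^{i\phi}$, with $\phi$ taken modulo $2\pi/s$, and $w=\xi^s$. The Laughlin state at $\nu=1/q$ has probability density

$$
|\Psi_N|^2\propto\prod_{i<j}|w_i-w_j|^{2q}\prod_{i=1}^N r_i^{2a}\,e^{-r_i^2/2-W(\xi_i)} \tag{1}
$$

with respect to the area $dA$. Here $s>0$ and $a>-1$ are real. For $W=0$ the orbitals have angular momenta $a,a+s,a+2s,\dots$, as in Ref. [1].

The real function $W$ describes an imperfect tip. We assume that it has bounded support and is $C^1$ away from the tip, that $r|\nabla W|$ is bounded, and that $r^{2a}e^{-W}=O(r^{2a'})$ as $r\to0$ for some $a'>-1$. This includes a rounded apex, a smeared flux and local magnetic disorder. We require neither smallness nor rotational symmetry.

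Let $\rho_N$ be the density of (1) and $\rho_0=\nu/2\pi$. The observables in a window of radius $R$ are

$$
\delta N=\int_{r<R}(\rho_N-\rho_0)\,dA,\qquad
\Delta M_2=\int_{r<R}\Big(\frac{r^2}{2}-1\Big)(\rho_N-\rho_0)\,dA .
$$

**Theorem.** *Let $q\in\{2,3\}$. There are constants $C,\mu,r_0>0$, depending only on $q,s,a,W$, with the following properties. The limit $\rho=\lim_N\rho_N$ exists away from the tip, and $|\rho-\rho_0|\le Ce^{-\mu r}$ for $r\ge r_0$. For all $N$ and all $r_0\le R\le\mu\sqrt N$,*

$$
\delta N=\nu\bar s\Big(1-\frac1s\Big)-\frac{\nu a}{s}, \tag{2}
$$

$$
\Delta M_2+\frac12\int r\,\partial_rW\,\rho_N\,dA
=\frac{c-12\nu\bar s^2}{24}\Big(s-\frac1s\Big)+\frac{\nu a}{2}\Big(2\bar s-\frac as\Big), \tag{3}
$$

*with errors at most $Ce^{-\mu R}$, where $\bar s=q/2$ and $c=1$.*

For $W=0$, Eqn. (3) agrees with Ref. [4], whose flux parameter is $a/s$. The Laughlin formula printed in Ref. [1] omits the factor $\nu$ in the last term. This has no effect at $\nu=1$, where it was applied.

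We use one many-body result from the literature. Let $H_0=\sum_{i<j}P_{ij}$ act in the planar lowest Landau level, where $P_{ij}$ projects onto relative angular momentum $q-2$. The particles are bosons for $q=2$ and fermions for $q=3$. Then

$$
H_0^2\ge\gamma H_0\quad\text{for every particle number.} \tag{4}
$$

For fermions, uniform gaps were first proved on the sphere [10,11], and Gao [12] gives (4) with $\gamma=1/5$. For bosons, Seidel and Tang give $\gamma=3/250$ in Eqn. (29) of Ref. [13], with the proof in the archived material cited there. Each case of the theorem uses only its own version of (4).

## Electromagnetic Response

A cone is not a small perturbation of the plane. Liu and Zhu [14] transferred (4) to other bands using a particle-loss channel, but their bound requires all orbital norms to change by nearly the same factor, which fails on a cone.

We instead apply a loss channel around each point of a closed surface with a gently rounded tip. This shows that no eigenvalue can cross $\gamma/2$ while the surface is deformed into a round sphere, so the gap stays open (Appendix B). Exponential clustering follows (Appendix C). The sharp tip is then a local reweighting of the classical measure, and the distant closure of the surface can be removed (Appendix D).

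Write $z=\xi/\sqrt2$ and $dm=dA/2\pi$. Far from the tip, the fluid is homogeneous and isotropic up to exponentially small errors. Its density $n_*$ and connected pair function $h$, taken with respect to $dm$, satisfy

$$
\int h\,dm=\int|z|^2h\,dm=-n_* \tag{5}
$$

to the same accuracy. These are the neutrality and Stillinger–Lovett [15] conditions, which we derive from the gap.

## Gravitational Response

As in Refs. [4,16], we use a Ward identity. Dilating the particles inside the window relates $\Delta M_2$ to the pairs that straddle its boundary. With $\zeta=\log(z/z')$, such a pair enters with weight

$$
\frac12\coth\frac{s\zeta}{2}=\frac1{2s}\coth\frac\zeta2+\frac1{12}\Big(s-\frac1s\Big)\zeta+O(\zeta^3). \tag{6}
$$

The first term is the planar one. The second picks out the second moment of $h$ and contributes $qn_*(s-1/s)/24$ to $\Delta M_2$. The leading order of the same identity forces $qn_*=1$, so $c=1$ (Appendix E).

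For the cone of Ref. [1], with $s=3$ and $W=0$, the limiting values are:

| | $a=0$ | $a=1$ | $a=2$ |
|---|---|---|---|
| $\delta N$ at $\nu=1/2$ | $1/3$ | $1/6$ | $0$ |
| $\Delta M_2$ at $\nu=1/2$ | $-5/9$ | $-5/36$ | $1/9$ |
| $\delta N$ at $\nu=1/3$ | $1/3$ | $2/9$ | $1/9$ |
| $\Delta M_2$ at $\nu=1/3$ | $-8/9$ | $-4/9$ | $-1/9$ |

## Outlook

For $s\ne1$, the density near a single ideal tip determines $\nu$, $\bar s$ and $c$ of these two fluids, with exponentially small error. For an imperfect tip, $\delta N$ is unchanged, and Eqn. (3) gives the exact correction to $\Delta M_2$.

Our constants are not explicit, so the theorem does not say how many photons an experiment needs. It also does not cover electrostatic disorder or Landau level mixing, which change the form of (1). The bosonic Moore–Read Hamiltonian is now known to be gapped [13], and its predicted $c=3/2$ is a natural next target. That would require a replacement for the Coulomb gas Ward identity.

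## Appendix A: Methods

Positive constants $C$ and $\mu$ may change from line to line. They never depend on particle number, total flux or position. We write $d$ for geodesic distance, $n_k$ for the $k$-point function with respect to $dm$, and $n_2^T=n_2-n_1n_1$.

### Surfaces

A positive profile $F$ on $(0,K)$ defines a surface of revolution with metric $dp^2/2F+2F\,d\theta^2$. Its Gauss curvature is $-F''$, and $dm=dp\,d\theta/2\pi$. Define $\tau$ and $U$ by

$$
d\tau=dp/F,\qquad dU=p\,d\tau .
$$

Then $w=e^{\tau/2+i\theta}$ is a holomorphic coordinate, and $e^{-U}$ is the weight of a unit magnetic field. The cone has $F=p/s$ and $U=sp=r^2/2$. The round sphere has $F=p(K-p)/K$.

Let $K\ge\Lambda_0^2$ be an integer and put $\Lambda^2=\Lambda_0^2+\min(p,K-p)$. We call a smooth $F$ on $[0,K]$ *admissible* if it vanishes at both ends and

$$
F'(0)=-F'(K)=1,\qquad F\ge\mu\min(p,K-p),\qquad |F^{(j)}|\le C_j\Lambda^{2-2j}\quad(j\ge1). \tag{A1}
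$$

The constants in (A1) are fixed first, and $\Lambda_0$ is then taken large. For suitable constants, the admissible profiles form a convex set containing the round sphere. The lowest Landau level $\mathcal H$ consists of the polynomials in $w$ of degree at most $K$, with the norm of $L^2(e^{-U}dm)$.

After lengths are divided by $\Lambda(x)$, the metrics near a point $x$ form a compact family of smooth metrics. Hence there are a holomorphic coordinate $z$ and a frame, centered at $x$, in which the weight is $e^{-|z|^2+O(|z|^3/\Lambda)}$ and $dm=(1+O(|z|/\Lambda))\,d^2z/\pi$, with corresponding derivative bounds. On the disc $D=\{|z|\le\Lambda(x)^{1/4}\}$ these errors are $O(\Lambda_0^{-1/4})$. Since the curvature is $O(\Lambda_0^{-2})$, volume comparison gives $\int e^{-\mu d(x,y)}dm(y)\le C$ for fixed $\mu$ and large $\Lambda_0$. In fact this holds for every $\mu>0$: by (A1), parallels have length at most $C$ times their distance to the nearer pole, so balls have at most quadratic area growth.

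### The band projector

Let $\Pi$ project onto $\mathcal H$, and let $\Pi_0(z,z')=e^{z\bar z'-|z|^2/2-|z'|^2/2}$ be the planar kernel. We need two standard facts.

**(P1)** $|\Pi(x,y)|\le Ce^{-\mu d(x,y)}$.

**(P2)** On bounded parts of the chart, $\Pi\to\Pi_0$ uniformly as $\Lambda_0\to\infty$. On a flat ball of radius $\varrho$ about $x$, $\Pi(x,\cdot)-\Pi_0(x,\cdot)$ has $L^2$ norm $O(e^{-\mu\varrho})$.

Both follow from Hörmander's inequality $\|(1-\Pi)f\|\le C\|\bar\partial f\|$ [17], which holds because the magnetic field dominates the curvature.

For (P1), conjugate the gapped operator $\bar\partial^*\bar\partial$ by $e^g$, where $g$ has a small Lipschitz constant [18]. The Riesz formula gives $\|e^g\Pi e^{-g}\|\le C$, and the mean-value inequality makes the bound pointwise.

For (P2), cut off the planar coherent state radially. It reproduces the value at its center and is holomorphic, in both cases up to the stated errors, so Hörmander's inequality shows that it is close to $\Pi(\cdot,x)$. Cauchy's formula extends both facts to derivatives.

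### The parent Hamiltonian

Let $\psi$ be the annihilation field of $\mathcal H$ in a unit frame, and $\hat\psi$ the same field in a holomorphic frame. Set

$$
B_x=\psi^2\ \ (q=2),\qquad B_x=\sqrt2\,\psi\,\partial_z\psi\ \ (q=3),\qquad H=\int B_x^\dagger B_x\,dm,
$$

using the chart centered at $x$. On the plane, $H=H_0$. Multiplying $\psi$ by a function multiplies $B$ by its square; for fermions this uses $\psi^2=0$.

The zero modes are the states divisible by $\Delta^q$, where $\Delta=\prod_{i<j}(w_i-w_j)$. Their number in each particle sector depends only on $K$. Annihilation operators commute with $B$ and therefore preserve zero modes.

With $S=1+H$, we have

$$
\|\psi(x)\Phi\|\le C\|S^{1/4}\Phi\|,\qquad \|\psi(x)\psi(y)\Phi\|\le C\|S^{1/2}\Phi\|. \tag{A2}
$$

For fermions this is immediate. For bosons, $\hat n_x=\psi^\dagger(x)\psi(x)$ satisfies $\hat n_x^2=\Pi(x,x)\hat n_x+B_x^\dagger B_x$. The mean-value inequality for the holomorphic section $B_x\Phi$ gives $B_x^\dagger B_x\le CH$. Thus $\hat n_x^2\le CS$, and taking square roots gives the first bound. Normal ordering $\hat n_x\hat n_y$ and using Cauchy–Schwarz gives the second.

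We call $\int f\psi\,dm$ a *smeared field* of size $\|f\|_{L^1}$. The bounds (A2) extend to smeared fields, multiplied by their sizes. By Cauchy's formula, covariant derivatives of $\psi(x)$ are smeared fields of bounded size supported near $x$.

Define $(\mathsf D\Phi)(x)=B_x\Phi$, so that $H=\mathsf D^*\mathsf D$. Since the $B_x$ commute,

$$
\mathsf DH=G\mathsf D,\qquad (G\beta)(x)=H\beta(x)+\int\Gamma(x,y)\beta(y)\,dm(y), \tag{A3}
$$

where $\Gamma(x,y)=[B_x,B_y^\dagger]$. The self-adjoint operator $G$ is a real-space form of the spectator operator of Ref. [13].

In normal order, $\Gamma$ is a scalar plus bilinear terms, each containing $\Pi(x,y)$ or a derivative of it. By (P1), (A2) and the Schur test,

$$
\|S^{-1/4}\Gamma(x,y)S^{-1/4}\|\le Ce^{-\mu d(x,y)},\qquad G+C_1\ge S/2 \tag{A4}
$$

for some constant $C_1$. The same bounds hold on the plane, where we add a subscript $0$. We always work at fixed total particle number, so all operators are bounded.

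## Appendix B: Transferring the Gap to Curved Space

**Proposition 1.** *If $\Lambda_0$ is large enough, then on every admissible surface and for every particle number, $H$ has no spectrum in $(0,\gamma/2]$.*

### Localizing the planar inequality

Choose a smooth real function $g$ that vanishes on $[\gamma,\infty)$ and satisfies $E+g(E)^2\ge3\gamma/4$ for $E\ge-C_1$. If $\beta_0=\mathsf D_0\Phi_0$, then (4) and (A3) give

$$
g(G_0)\beta_0=\mathsf D_0\,g(H_0)\Phi_0=0 .
$$

Let $\chi$ be a bounded real function of the pair position with Lipschitz constant $C/L$. It commutes with the term $H_0$ in $G_0$. By (A4), the resolvent $Y=(G_0+C_1)^{-1}$ therefore satisfies $\|[Y,\chi]\|\le C/L$.

Write $g(G_0)$ as a smooth compactly supported function of $Y$. Its Fourier representation gives $\|[g(G_0),\chi]\|\le C/L$. Applying $G_0+g(G_0)^2\ge3\gamma/4$ to $\chi\beta_0$, we obtain

$$
\langle\chi\beta_0,G_0\chi\beta_0\rangle\ge\tfrac34\gamma\|\chi\beta_0\|^2-CL^{-2}\|\beta_0\|^2. \tag{B1}
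$$

This remains true in the presence of auxiliary modes on which $H_0$ does not act.

### A loss channel around each point

Fix a large $L$ and put $\epsilon=L^{-3}$. We take $\Lambda_0$ large in terms of $L$. Constants below are independent of $\Lambda_0$, and independent of $L$ unless written $C_L$.

Around a point $x_0$, rescale the chart so that the weight on $D$ is $(1+o(1))e^{-(1-\epsilon)|z|^2}$. Define $T$ by restricting a section to $D$, regarding it as a function in $L^2(e^{-|z|^2}d^2z/\pi)$, projecting onto the planar lowest Landau level, and multiplying by $1-\epsilon$. Comparison of the weights shows that $T$ is a contraction.

Let $\mathcal U$ be the second quantization of the isometry $f\mapsto(Tf,\sqrt{1-T^*T}f)$. Then $\psi_0(z)\,\mathcal U=\mathcal U\,\tilde\psi(z)$, where

$$
\tilde\psi(z)=(1-\epsilon)\int_D\Pi_0(z,z')\,e^{-|z'|^2/2}\hat\psi(z')\,\frac{d^2z'}{\pi}.
$$

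Here $e^{-|z'|^2/2}\hat\psi(z')=(1+o(1))e^{-\epsilon|z'|^2/2}\psi(z')$. There are two cases.

- For $z\in D/2$, the mean-value property gives $\tilde\psi(z)=(1-\epsilon)e^{-|z|^2/2}\hat\psi(z)$, up to a smeared field of size $Ce^{-\mu\Lambda(x_0)^{1/2}}$.
- For $z\notin D/2$, $\tilde\psi(z)$ is itself a smeared field of size $Ce^{-\mu\epsilon|z|^2}$.

The same estimates hold for the covariant derivative. The pair operator built from $\tilde\psi$ is therefore

$$
\tilde B_z=\lambda(z)B_z+\mathcal E_z .
$$

The function $\lambda$ is supported in $D/2$, equals $1+O(1/L)$ for $|z|\le CL$, and satisfies

$$
\lambda^2\,\frac{d^2z}\pi\le(1+C\epsilon)\,e^{-\epsilon|z|^2}dm. \tag{B2}
$$

By (A2), the remainder obeys $\|\mathcal E_z\Phi\|\le e(z)\|S^{1/2}\Phi\|$, with

$$
\int e(z)^2\,d^2z\le\eta(x_0):=C_L\,e^{-\mu\epsilon\Lambda(x_0)^{1/2}} .
$$

Let $H\Phi=E\Phi$ with $\|\Phi\|=1$ and $E\le1$, and put $\beta=\mathsf D\Phi$. By (A3) and (A4),

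$$
\|\beta\|^2=E,\qquad\langle\beta,G\beta\rangle=E^2,\qquad\|S^{1/2}\beta\|^2\le CE. \tag{B3}
$$

Apply (B1) with $\Phi_0=\mathcal U\Phi$, so that $\beta_0(z)=\mathcal U\tilde B_z\Phi$. Take $\chi(x)=\chi_1(d(x,x_0)/L)$, where $\chi_1$ is a fixed smooth bump. Three estimates convert the result to the curved surface.

1. Since $\mathcal E_z$ commutes with every $B_y$, we have $\|S^{1/2}\mathcal E_z\Phi\|^2\le e(z)^2\big(\|S^{1/2}\Phi\|^2+\|S^{1/2}\beta\|^2\big)\le Ce(z)^2$.
2. By (B2), $\mathcal U^*H_0\,\mathcal U=\int\tilde B^\dagger\tilde B\,d^2z/\pi\le(1+C\epsilon)H+C\epsilon^{-1}\eta S\le H+C\epsilon S$.
3. The kernel $\mathcal U^*\Gamma_0\,\mathcal U$ is the normal-ordered $\Gamma_0$ with $\psi_0$ replaced by $\tilde\psi$. On the support of $\chi$, (P2) and $\epsilon L^2=1/L$ show that it differs from $\Gamma$ by at most $C\min(L^{-1},e^{-\mu d})$ in the norm of (A4). The Schur norm of this difference is $O(L^{-1/2})$.

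Combining these with Cauchy–Schwarz gives

$$
\begin{aligned}
\langle\chi\beta,G\chi\beta\rangle\ge{}&\tfrac34\gamma\|\chi\beta\|^2-CL^{-1/2}\|S^{1/2}\chi\beta\|^2\\
&-CL^{-2}\int_De^{-\epsilon|z|^2}\|\beta(z)\|^2dm-C_L\,\eta(x_0).
\end{aligned} \tag{B4}
$$

### Averaging and deforming

Integrate (B4) over $x_0$. We have

$$
\int\chi(x)\chi(y)\,dm(x_0)=V\Big[1+O\Big(\frac{1+d(x,y)}{L}\Big)\Big],
$$

where $V\asymp L^2$ is the planar value at $x=y$. After division by $V$, the third term of (B4) contributes at most $CL^{-4}\epsilon^{-1}E=CE/L$. Using (A4) and (B3),

$$
E^2\ge\big(\tfrac34\gamma-CL^{-1/2}\big)E-\delta,\qquad
\delta=C_L\int_0^\infty e^{-\mu\epsilon(\Lambda_0^2+p)^{1/4}}dp .
$$

Choose $L$ so that the bracket exceeds $2\gamma/3$, and then $\Lambda_0$ so that $\delta<\gamma^2/12$. It follows that $\gamma/2$ is not an eigenvalue on any admissible surface.

On the round sphere we can take $D=\mathbb C$ in the stereographic chart. Indeed, $\log(1+t)\le t$ shows that $T$ is a contraction and that (B2) holds on all of $\mathbb C$, once $K\ge C/\epsilon$. Sections are now entire, so $\mathcal E_z=0$ and $\delta=0$. The round sphere therefore has no spectrum in $(0,2\gamma/3)$.

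Now join any admissible profile to the round one by a straight line. In each finite-dimensional particle sector, the eigenvalues move continuously and never equal $\gamma/2$. The number below $\gamma/2$ is thus constant. On the sphere it equals the number of zero modes, which is also constant. This proves Proposition 1. ∎

From now on $\Lambda_0$ is fixed.

## Appendix C: Clustering and Local Symmetry

Let $\Omega$ be the normalized state $\Delta^q$ on an admissible surface with $K\ge q(N-1)$. It is the only $N$-particle zero mode with its total degree. If $K=q(N-1)$, it is the only $N$-particle zero mode, and there is none with $N+1$ particles.

### Clustering

**Proposition 2.** *We have $n_k\le C^k$. If $K=q(N-1)$, then for lists $\mathbf x$ and $\mathbf y$ of $j$ and $k$ points,*

$$
|n_{j+k}(\mathbf x,\mathbf y)-n_j(\mathbf x)n_k(\mathbf y)|\le C^{j+k}\sqrt{j!\,k!}\;e^{-\mu d(\mathbf x,\mathbf y)}. \tag{C1}
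$$

*For larger $K$, the same bound holds after averaging over joint rotations of $\mathbf y$, with $d$ the distance from $\mathbf x$ to the orbit of $\mathbf y$.*

*Proof.* The first claim follows from (A2), since $\psi$ preserves zero modes.

Say that a number-conserving operator $A$ is concentrated on a set $\Sigma$ with amplitude $b$ if $\|e^{\mu_1d(\cdot,\Sigma)}\mathsf DA\Omega\|\le b$. Here $\mu_1>0$ is fixed and sufficiently small. Let $A'$ be concentrated on $\Sigma'$ with amplitude $b'$. If $K=q(N-1)$, or if $A'$ is rotation invariant, the zero-mode part of $A'\Omega$ is a multiple of $\Omega$. Then (A3) gives

$$
\langle A^\dagger A'\rangle-\langle A^\dagger\rangle\langle A'\rangle=\int_0^\infty\langle\mathsf DA\Omega,e^{-tG}\mathsf DA'\Omega\rangle\,dt .
$$

By Proposition 1, the integrand is at most $bb'e^{-\gamma t/2}$ in modulus.

For $f=\mu_1d(\cdot,\Sigma)$, the bound (A4) gives $\operatorname{Re}(e^{-f}Ge^f)\ge-C$. So the integrand is also at most $bb'e^{Ct-\mu_1d(\Sigma,\Sigma')}$. Splitting the integral at a small multiple of $d(\Sigma,\Sigma')$ yields

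$$
|\langle A^\dagger A'\rangle-\langle A^\dagger\rangle\langle A'\rangle|\le Cbb'e^{-\mu d(\Sigma,\Sigma')}. \tag{C2}
$$

This is a version of the principle that a gap implies clustering [19].

Take $A=\psi^\dagger(\mathbf x)\psi(\mathbf x)$, where $\psi(\mathbf x)=\prod_i\psi(x_i)$. Wick's theorem and (A2) give $\|\psi^\dagger(\mathbf x)\Phi\|\le C^j\sqrt{j!}\,\|\Phi\|$ for any zero mode $\Phi$. Commuting $B_y$ through $\psi^\dagger(\mathbf x)$ produces $O(j^2)$ terms, each with a factor $O(e^{-\mu d(y,x_i)})$. Hence $A$ is concentrated on $\mathbf x$ with amplitude $C^j\sqrt{j!}$. Its rotational average is concentrated on the orbit with the same amplitude.

Finally, normal ordering the product of two such operators creates at most $2^{j+k}\sqrt{j!\,k!}$ extra terms. Each has expectation at most $C^{j+k}e^{-\mu d(\mathbf x,\mathbf y)}$. Thus (C2) gives (C1). ∎

### Flat regions

**Proposition 3.** *Let $K=q(N-1)$, and let $|z|<4\varrho$ be a flat disc with $\varrho$ large.*

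*(i) For arguments in $|z|\le\varrho$, the derivatives of $n_1$ and $n_2$ under translations and rotations are $O(e^{-\mu\varrho})$.*

*(ii) For $g=1$ and $g=|z|^2$, $\int_{|z|<3\varrho}g\,n_2^T(0,z)\,dm=-n_1(0)+O(e^{-\mu\varrho})$.*

*(iii) $n_1(0)\ge\mu$.*

*Proof.* Let $J=\int_{|z|<3\varrho}g\,\psi^\dagger\psi\,dm$, where $g$ is $1$, $z+\bar z$, $i(z-\bar z)$ or $|z|^2$. On the plane, projected multiplication by $g$ is the operator $\mathcal D=1$, $z+\partial$, $i(z-\partial)$ or $z\partial+1$, respectively.

For $|z|\le2\varrho$, (P1), (P2) and the mean-value property give

$$
[\psi(z),J]=e^{-|z|^2/2}\,\mathcal D\hat\psi(z) \tag{C3}
$$

up to a smeared field of size $O(e^{-\mu\varrho})$. The same holds after one derivative.

Write $\mathcal D=v\partial+\sigma$. Its induced action on the holomorphic pair field $\hat B$ is $v\partial+2\sigma+(q-2)v'$. Since $\hat B(z)\Omega$ vanishes identically, we get $\|B_zJ\Omega\|=O(e^{-\mu\varrho})$ for $|z|\le2\varrho$. Elsewhere $\|B_xJ\Omega\|\le C\varrho^2$, with exponential decay outside $|z|<3\varrho$. So $J$ is concentrated on the complement of $|z|<2\varrho$ with amplitude $C\varrho^3$.

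By (C2), $J$ has covariance $O(e^{-\mu\varrho})$ with $A=\psi^\dagger(\mathbf x)\psi(\mathbf x)$, for one or two points in $|z|\le\varrho$. In particular, $\langle[J,A]\rangle=O(e^{-\mu\varrho})$. The three nontrivial operators $\mathcal D$ generate magnetic translations and rotations, so (C3) gives (i).

For (ii), take $A=\psi^\dagger(0)\psi(0)$. The covariance equals

$$
\int_{|z|<3\varrho} g\,n_2^T(0,z)\,dm+\langle\psi^\dagger(0)[\psi(0),J]\rangle .
$$

For both choices of $g$ we have $\mathcal D\hat\psi(0)=\hat\psi(0)$, so the last term is $n_1(0)+O(e^{-\mu\varrho})$.

For (iii), recall that there are no zero modes with $N+1$ particles. Proposition 1 applied to $\psi^\dagger(0)\Omega$ gives

$$
\tfrac\gamma2\big[\Pi(0,0)-n_1(0)\big]\le\int\|[B_y,\psi^\dagger(0)]\Omega\|^2dm(y)\le C\int e^{-\mu d(0,y)}n_1(y)\,dm(y).
$$

By (i), the right side is at most $Cn_1(0)+o(1)$ as $\varrho\to\infty$. Since $\Pi(0,0)\to1$, (iii) follows. ∎

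## Appendix D: Restoring the Sharp Tip and the Open Edge

### Capped cones

Fix a smooth profile $F_1$, positive on $(0,1)$, with $F_1=p/s$ for $p\le1/2$ and $F_1=1-p$ for $p\ge3/4$. For large real $\kappa$, the profile $F_\kappa(p)=\kappa F_1(p/\kappa)$ describes our cone closed by a distant cap. Normalize $\tau$ and $U$ to agree with the cone for $p\le\kappa/2$.

Put $\alpha=a/s$ and $\kappa_N=q(N-1)+\alpha$. For $\kappa\ge\kappa_N$, define the ensemble

$$
\mathbb P_{N,\kappa}\propto|\Delta|^{2q}\prod_i e^{\alpha\tau_i-U_i-W_i}\,dm_i .
$$

At fixed $N$ it tends to (1) as $\kappa\to\infty$. Indeed, $e^{(k+\alpha)\tau-U}$ decreases for $p>k+\alpha$, so the cap makes a vanishing contribution to each fixed moment of $|w|^2$.

Let $K=\lfloor\kappa-\alpha\rfloor$. Define a second profile by $\tilde F(\tilde p)=F_\kappa(\tilde p+\alpha)$ on $[\Lambda_0^2,K-\Lambda_0^2]$. In the two end intervals, join it to $\tilde p$ and to $K-\tilde p$ with smooth cutoffs on the scale $\Lambda_0^2$. This profile is admissible with constants independent of $\Lambda_0$ and $\kappa$, provided $\Lambda_0^2\ge4(|\alpha|+1)$ and $\kappa$ is large.

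Identify the two surfaces through $w$. Between the end intervals their metrics agree, and we can take $\tilde U=U-\alpha\tau$. Hence $\mathbb P_{N,\kappa}$ is the law of $\Omega$ on the smooth surface, reweighted by $\prod_i\varphi(x_i)$. The function $\varphi$ equals $1$ outside two cores of bounded size.

- In the core at the tip, $\varphi$ is independent of $\kappa$. It is $O(\tilde p^{(a'+1)/s-1})$, and $|\log\varphi|\le C(1+|\log\tilde p|)$.
- In the core at the opposite pole, $\varphi$ is radial and comparable to $(K-\tilde p)^{\kappa-\alpha-K}$, uniformly in $\kappa$. This core is absent when $\kappa=\kappa_N$.

Thus $\varphi-1$ and $\log\varphi$ are uniformly bounded in $L^1$.

### Reweighting

In the rest of this appendix, densities refer to $dm$ on the smooth surface. The reweighted correlation functions are

$$
n_k^\varphi(\mathbf x)=\frac{Z(\mathbf x)}{Z(\emptyset)}\prod_i\varphi(x_i),\qquad
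Z(\mathbf x)=\sum_{j\ge0}\frac1{j!}\int n_{k+j}(\mathbf x,\mathbf y)\prod_{i=1}^j(\varphi(y_i)-1)\,dm(y_i).
$$

Jensen's inequality gives $Z(\emptyset)\ge\exp\int n_1\log\varphi\,dm\ge\mu$. Since $\sum_jC^j/\sqrt{j!}$ converges, we may apply (C1) term by term. Each $Z$ then factorizes, with exponentially small error, whenever its arguments and the cores split into two distant groups.

For $\kappa=\kappa_N$ this gives

$$
|n_2^{\varphi,T}(x,y)|\le C\varphi(x)\varphi(y)e^{-\mu d(x,y)},\qquad
|n_k^\varphi(\mathbf x)-n_k(\mathbf x)|\le Ce^{-\mu d(\mathbf x,\,\mathrm{core})}. \tag{D1}
$$

The second bound is for $k\le2$ and points outside the core. For the first, note that one of $x,y$ lies at distance at least $d(x,y)/2-C$ from both the core and the other point.

### Removing the cap

**Proposition 4.** *The densities of (1) and of $\mathbb P_{N,\kappa_N}$ have a common limit. On $p\le\kappa_N/4$, both differ from it by at most $C\varphi\,e^{-\mu\sqrt N}$.*

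*Proof.* Let $\omega$ be the $\kappa$-derivative, at fixed $w$, of the logarithm of the one-particle measure. It is radial and vanishes for $p\le\kappa/2$. The scaling relation $U_\kappa(\tau)=\kappa U_1(\tau-s\log\kappa)$ gives $|\omega|\le C[1+\log(\kappa/(\kappa-p))]$. For $x$ in the stated region,

$$
\partial_\kappa n_1^\varphi(x)=\int n_2^{\varphi,T}(x,y)\,\omega(y)\,dm(y).
$$

Because $\omega$ and the far core are radial, we may average $y$ and the points of that core jointly over rotations. Their orbit lies at distance at least $\mu\sqrt\kappa$ from $x$ and the tip core.

The averaged form of (C1) now factorizes all four terms in $Z(x,y)Z(\emptyset)-Z(x)Z(y)$, and the leading parts cancel. Thus $|\partial_\kappa n_1^\varphi(x)|\le C\varphi(x)e^{-\mu\sqrt\kappa}$. After integration, the densities for all $\kappa\in[\kappa_N,\infty]$ agree to the claimed accuracy.

Next, conditioning $\mathbb P_{N+1,\kappa_{N+1}}$ on a particle at the far pole gives exactly $\mathbb P_{N,\kappa_{N+1}}$. That pole is the center of a large flat disc, so its density is bounded below by Proposition 3(iii) and (D1). By (D1), the conditioning changes the density at $x$ by $O(\varphi(x)e^{-\mu\sqrt N})$.

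Successive values of $N$ therefore give densities that differ by this amount, and summing over $N$ proves the claim. ∎

## Appendix E: Connection of $\delta N$ and $\Delta M_2$ to $\bar s$ and $c$

We work with $\mathbb P_{N,\kappa_N}$, drop the superscript $\varphi$, and refer densities to $dm$ on the cone. Put $u=r^2/2=|z|^2$. Let $r_N\asymp\sqrt N$ be the radius at which $p=\kappa_N/4$.

### The fluid away from the tip

Every point with $r_0\le r\le r_N$ is the center of a flat disc of radius $\mu r$. Integrating Proposition 3(i) along rays and using (D1), we find a constant $n_*\ge\mu$ with

$$
|n_1-n_*|\le Ce^{-\mu r}\qquad(r_0\le r\le r_N). \tag{E1}
$$

In the same way, for $r_N/2\le r\le r_N$ and separations up to $\mu r_N$, we have $n_2^T=h(|z-z'|)+O(e^{-\mu r_N})$. Set $h=0$ at larger separations. By (C1), $h$ decays exponentially. By Proposition 3(ii), it satisfies (5) up to $O(e^{-\mu r_N})$. At this stage $n_*$ and $h$ may depend on $N$.

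Define

$$
Q=\int_{r<r_N}(n_1-n_*)\,dm,\qquad
M=\int_{r<r_N}\Big[u\,(n_1-n_*)+\tfrac12r\,\partial_rW\,n_1\Big]dm .
$$

Consider a window $I=\{u<X\}$ with $r_N^2/4\le X\le r_N^2/2$. Its mean particle number is $\mathcal N=n_*X/s+Q+O(e^{-\mu r_N})$.

### The Ward identity

Differentiating the probability density gives the exact relation

$$
\xi\partial_\xi n_1=(a-u-\xi\partial_\xi W)\,n_1+qs\int\frac{w}{w-w'}\,n_2\,dm'.
$$

Integrate over $I$ and take the real part. There is no boundary term at the tip, because $un_1=O(u^{a'+1})$. Up to $O(e^{-\mu r_N})$,

$$
-Q=a\mathcal N-\frac{n_*X^2}{2s}-M+qs\operatorname{Re}\int_I\!\int\frac{w}{w-w'}\,n_2\,dm'\,dm. \tag{E2}
$$

On $I\times I$, symmetrization replaces the kernel by $1/2$. On $I\times I^c$, the disconnected part is $O(e^{-\mu r_N})$. Indeed, the angular average of the kernel over $w'$ vanishes there, and (D1) shows that $n_1$ is radial outside $I$ up to exponentially small terms.

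Particle conservation gives $\int n_2^T\,dm'=-n_1$. The double integral in (E2) therefore equals

$$
\tfrac12\mathcal N^2-\tfrac12\mathcal N+\Theta+O(e^{-\mu r_N}),\qquad
\Theta=\frac12\int_I\!\int_{I^c}\frac{w+w'}{w-w'}\,n_2^T\,dm'\,dm .
$$

### The boundary term

The kernel in $\Theta$ is bounded by $C(1+r_N/d)$. By (D1), pairs with $d>\sqrt{r_N}$ contribute less than any power of $1/X$. For the remaining pairs we replace $n_2^T$ by $h$ and unroll the cone. To the same accuracy,

$$
\Theta=\frac1s\iint_{|z|^2<X<|z'|^2}\frac12\coth\frac{s\zeta}2\;h(|z-z'|)\,\frac{d^2z\,d^2z'}{\pi^2},
$$

where the integral runs over nearby pairs in the plane. Insert (6), and evaluate its three terms apart from their coefficients.

**The planar term.** The kernel $\frac12\coth\frac\zeta2=\frac z{z-z'}-\frac12$ is antisymmetric, so we may extend the $z'$ integral to the whole plane. The pole then averages to zero. By (5), the integral is $-\frac X2\int h\,dm=n_*X/2$.

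**The linear term.** The imaginary part of $\zeta$ drops out by reflection symmetry. Let $y=z'-z$, and let $y_\perp$ be its outward normal component. Then

$$
\operatorname{Re}\zeta=-y_\perp/\sqrt X+O(|y|^2/X).
$$

The boundary has length $2\pi\sqrt X$. Per unit length, the pairs that cross it have measure $\max(y_\perp,0)+O(|y|^2/\sqrt X)$. Up to $O(X^{-1/2})$, the integral is

$$
-\frac2\pi\int\max(y_\perp,0)^2\,h\,d^2y=-\frac12\int|y|^2h\,dm=\frac{n_*}2 .
$$

**The remainder.** The $O(\zeta^3)$ term contributes $O(\sqrt X\cdot X^{-3/2})$.

Altogether,

$$
\Theta=\frac{n_*X}{2s^2}+\frac{n_*}{24s}\Big(s-\frac1s\Big)+O(X^{-1/2}).
$$

### Extracting the invariants

Substituting into (E2) and collecting powers of $X$, we find

$$
\begin{aligned}
&\frac{n_*(qn_*-1)}{2s}\,X^2+n_*\Big[qQ+\frac as-\frac q2\Big(1-\frac1s\Big)\Big]X\\
&\quad+Q-M+\Big(a-\frac{qs}2\Big)Q+\frac{qs}2Q^2+\frac{qn_*}{24}\Big(s-\frac1s\Big)=O(X^{-1/2}).
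\end{aligned}
$$

This holds uniformly for $r_N^2/4\le X\le r_N^2/2$. Evaluating it at three equally spaced values shows that all three coefficients tend to zero as $N\to\infty$. Since $n_*\ge\mu$, the first two give

$$
n_*\to\frac1q,\qquad Q\to\frac12\Big(1-\frac1s\Big)-\frac a{qs}.
$$

The third then gives

$$
M-Q\to\frac{1-3q}{24}\Big(s-\frac1s\Big)+\frac a2-\frac{a^2}{2qs}.
$$

These are the right sides of (2) and (3), with $\bar s=q/2$ and $c=1$.

By Proposition 4 and (E1), the limiting density exists and satisfies $|\rho-\rho_0|\le Ce^{-\mu r}$. Dominated convergence identifies the limits of $Q$ and $M-Q$ with the left sides of (2) and (3), evaluated for $\rho$ on the whole cone.

Restricting to $r<R$ changes these integrals by $O(e^{-\mu R})$. By Proposition 4, replacing $\rho$ with $\rho_N$ changes them by $O(R^4e^{-\mu\sqrt N})$. For $R\le\mu\sqrt N$, both errors have the stated form. This proves the theorem. ∎
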